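\documentclass[a4paper,12pt]{amsart}

\usepackage[textwidth=420pt,textheight=630pt,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{\textnormal{(\theenumi)}}

\renewcommand\phi{\varphi}
\renewcommand\epsilon{\varepsilon}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\PN}{\PP^N}
\newcommand{\Pv}{(\PP^N)^{\vee}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gr}{\mathbb{G}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sL}{\mathscr{L}}
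\newcommand{\sK}{\mathscr{K}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\lin}[1]{\langle #1 \rangle}
\newcommand\Step[1]{\par\smallskip\emph{Step #1.}}
\DeclareMathOperator{\Hom}{Hom}

\title[Gauss maps without separability]%
{Linearity of Gauss fibers without separability, \\
and its applications to complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We study fibers and images of Gauss maps in arbitrary characteristic,
  with no assumption of separability.
  Furukawa showed that a separable Gauss map has linear general fibers
  and that its image determines the variety.
  We obtain both conclusions from an inequality
  between the last two non-zero polar degrees.
  This leads to results on the following topics:
  (1) A numerical criterion, with the optimal constant,
  for linearity of general contact loci;
  (2) The conjecture of Kleiman and Piene that the Gauss map of a smooth
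  complete intersection is generically injective,
  which we prove together with its analogue for all higher Gauss maps;
  (3) Recovery of a smooth complete intersection from its Gauss image.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let $X \subsetneq \PN$ be an $n$-dimensional projective variety
over an algebraically closed field $K$ of characteristic $p \geq 0$,
and let $\gamma: X \dashrightarrow \Gr(n, \PN)$, $x \mapsto \TT_xX$, be its \emph{Gauss map}.
By the main theorem of Furukawa \cite[Theorem~3.1]{Furukawa},
if $\gamma$ is separable, then its graph is a family of linear varieties over
the \emph{Gauss image} $\overline{\gamma(X)}$,
and this family is determined by the image alone.
Hence general fibers of $\gamma$ are linear, and $X$ is the only variety
with separable Gauss map having that image.
Both conclusions fail for inseparable $\gamma$:
any projective variety occurs as a general fiber (Fukasawa \cite{Fukasawa}),
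and any subvariety of $\Gr(n,\PN)$ of dimension between $1$ and $n$
is the Gauss image of infinitely many varieties
(Furukawa and Ito \cite[Theorem~1.1]{FI}).

In this paper we replace separability by a condition on degrees.
Let $\mu_0 = \deg X, \mu_1, \dots, \mu_r$ be the non-zero \emph{polar degrees} of $X$,
where $r = r(X)$, and set
\[
h(X) := \mu_{r-1}/\mu_r
\]
(see \S\ref{sec:polar} for the definitions).
For example, if the dual variety $X^*$ is a hypersurface,
then $r = n$, and $\mu_n$ is the class of $X$.
Our main theorem, Theorem~\ref{thm:main}, compares two varieties having the same dual variety
in terms of $h$. It gives the results in the three subsections below.

\subsection{Linearity of general fibers of Gauss maps}

For $n \leq m < N$, the \emph{contact locus} of an $m$-plane $W \subset \PN$
is the closure of $\{\, x \in X^{sm} \mid \TT_xX \subset W \,\}$, with the reduced structure.
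A \emph{general $m$-th contact locus} is that of a general tangent $m$-plane.
For $m = n$, it is the closure of a general fiber of $\gamma$.

\begin{thm}[= Corollary~\ref{cor:linear}]\label{thm:intro-linear}
  Let $X \subset \PN$ be a projective variety, possibly singular, such that
  \begin{equation}\label{eq:half}
    h(X) < 1/2, \quad \text{or} \quad h(X) = 1/2 \ \text{ and } \ r(X) \geq 2.
  \end{equation}
  Then a general $m$-th contact locus is linear for every $m$;
  in particular, so is the closure of a general fiber of $\gamma$.
  Moreover, $X$ is the only variety satisfying \eqref{eq:half}
  with the given Gauss image, or with the given dual variety.
\end{thm}

The condition is optimal for every value of $r \geq 1$.
In each positive characteristic, $\gamma$ can have non-linear general fibers
when $r = 1$ and $h(X) = 1/2$,
and also when $r \geq 2$ and $h(X)$ is arbitrarily close to $1/2$
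(\S\ref{sec:sharp}).

Linearity of general $m$-th contact loci was known
for reflexive $X$ (Kleiman and Piene \cite[pp.~108--109]{KP}),
and more generally when the $m$-th Gauss map in the sense of Zak \cite[I, \S2]{Zak} is separable
(\cite{Furukawa} for $m = n$, and Furukawa and Ito \cite[Theorem~1.1]{FI2} for all $m$).
Neither of separability and \eqref{eq:half} implies the other,
so Theorem~\ref{thm:intro-linear} does not reprove these results;
its content is the inseparable case.
For a smooth curve, \eqref{eq:half} means that the genus is at least two,
and the generic injectivity of $\gamma$ is then a theorem of Kaji \cite{Kaji}.
In dimension $n \geq 2$, the condition holds, for instance,
for every smooth variety which is cut out on another variety
by a hypersurface of degree $\geq 3$ (Corollary~\ref{cor:normal}).

\subsection{Gauss maps of smooth complete intersections}

For smooth non-linear $X$, a separable Gauss map is birational \cite[Corollary~3.7]{Furukawa}.
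The Gauss map of a smooth complete intersection can be inseparable,
as for the Fermat hypersurface of degree $p+1$.
Kleiman and Piene \cite{KP} conjectured that it is nevertheless always generically injective,
that is, purely inseparable.
We prove this in the following stronger form.

\begin{thm}[= Theorem~\ref{thm:ci}]\label{thm:intro-ci}
  Let $X \subset \PN$ be a smooth non-linear complete intersection of dimension $n$,
  in any characteristic.
  Then, for every $m$ with $n \leq m < N$,
  a general tangent $m$-plane is tangent to $X$ at exactly one point.
  In particular, the Gauss map and the conormal map of $X$ are generically injective.
\end{thm}

The conjecture was studied in low dimensions in \cite{Kaji} and \cite{KP}.
Noma \cite{Noma} proved it for $X$ of general type with $n \geq 3$,
using stability of Frobenius pull-backs of $T_X$.
Arakelian and Speziali \cite[\S5]{AS} recently obtained pure inseparability
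for a class of Frobenius nonclassical hypersurfaces.
To our knowledge, the Fano and Calabi--Yau cases were open, even for hypersurfaces.

The idea of examining a non-diagonal component of the fiber product of the Gauss map with itself
goes back to these works of Kaji, Kleiman--Piene, and Noma.
We use it for the conormal map, and in place of stability we combine
one Chern class relation with the Khovanskii--Teissier inequalities.
Fano intersections of quadrics do not satisfy \eqref{eq:half},
and need a further argument.

\subsection{Recovery from Gauss images}

Homma \cite{Homma} showed that two distinct smooth plane curves have the same dual
only if they are conics in characteristic two with the same center.
We extend this to complete intersections of higher dimension.
Here the \emph{center} of a smooth odd-dimensional quadric in characteristic two
is the point common to all its tangent spaces.

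\begin{thm}[= Theorem~\ref{thm:unique}]\label{thm:intro-unique}
  Two distinct smooth non-linear complete intersections in $\PN$ of dimension $n \geq 2$
  have the same Gauss image if and only if $p = 2$, $n$ is odd,
  and they are quadrics in the same $(n+1)$-plane with the same center.
\end{thm}

The paper is arranged as follows.
In \S\ref{sec:polar} we recall polar degrees,
and prove an inequality for families of lines lying in moving hyperplanes.
In \S\ref{sec:main} we deduce the main theorem and show that its bound is optimal.
In \S\ref{sec:ci} we treat complete intersections.

\section{Polar degrees and families of lines in hyperplanes}
\label{sec:polar}

Varieties are irreducible and reduced.
We denote by $\PP(A)$ the space of one-dimensional subspaces of a vector space or a vector bundle $A$,
and write $\PN = \PP(V)$ and $\Pv = \PP(V^{\vee})$.
A point and a vector representing it are often denoted by the same letter.
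For a linear variety $L \subset \PN$, the set of hyperplanes containing $L$ is $L^* \subset \Pv$.

\begin{defn}
  Let $X \subsetneq \PN$ be a projective variety of dimension $n$.
  Its \emph{conormal variety} $C(X) \subset \PN \times \Pv$
  is the closure of the set of $(x,u)$ with $x \in X^{sm}$ and $\TT_xX \subset u$.
  It has dimension $N-1$, and the image of the \emph{conormal map} $C(X) \rightarrow \Pv$ is $X^*$.
  Let $H$ and $\xi$ be the pull-backs of the hyperplane classes of $\PN$ and $\Pv$.
  The \emph{polar degrees} of $X$ are
  \[
  \mu_k = \mu_k(X) := H^{n-k}\, \xi^{N-1-n+k} \cdot [C(X)] \qquad (0 \leq k \leq n).
  \]
  We set $\delta := N-1-\dim X^*$ and $r = r(X) := n-\delta$.
  Then $\mu_r > 0$, and $\mu_k = 0$ for $k > r$.
  We have $r = 0$ exactly when $X$ is linear.
  We set $h(X) := \mu_{r-1}/\mu_r$ if $r \geq 1$, and $h(X) := 0$ if $r = 0$.
\end{defn}

For general $u \in X^*$, the fiber of the conormal map has pure dimension $\delta$,
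and it is set-theoretically the contact locus of $u$.
Note also that the Gauss image determines $X^*$,
which is the set of hyperplanes containing some member of the Gauss image.

\begin{ex}\label{ex:ci}
  If $X$ is smooth, then $C(X) = \PP(N_{X/\PN}^{\vee}(1))$,
  and $\mu_k$ is the degree of the $k$-th term of $c(N_{X/\PN}^{\vee}(1))^{-1}$.
  For a non-linear smooth curve of degree $d$ and genus $g$, this gives
  $h(X) = d/(2d+2g-2)$.
  For a smooth complete intersection of multidegree $(e_1+1, \dots, e_c+1)$ with all $e_i \geq 1$,
  it gives
  \[
  \sum_{k=0}^n \mu_k t^k \equiv \frac{\deg X}{(1-e_1t) \cdots (1-e_ct)} \pmod{t^{n+1}}.
  \]
  Hence $r(X) = n$, and $h(X) \leq 1/e_i$ for each $i$, with strict inequality if $c \geq 2$.
  If $e_1 = \dots = e_c = e$, then
  \begin{equation}\label{eq:h-equal}
    h(X) = \frac{n}{e\,(n+c-1)}.
  \end{equation}
\end{ex}

\subsection{Intersection numbers of nef classes}
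\label{sec:nef}

Let $Z$ be a projective variety of dimension $d$.
We use three standard facts, valid in any characteristic
(see \cite[\S1.4, \S1.6]{Lazarsfeld}).

\smallskip
(A) A product of $d$ nef classes on $Z$ is non-negative,
and so is the product of $d-1$ nef classes with an effective Cartier divisor.
If $f, g$ are morphisms from $Z$ to projective spaces such that
$f$ is non-constant and $g$ is generically finite onto its image, then
$f^*\sO(1) \cdot (g^*\sO(1))^{d-1} > 0$.
(Take a divisor of the first class through a point at which $g$ is quasi-finite.)

\smallskip
(B) (Khovanskii--Teissier.)
For nef classes $\zeta, \xi$, the numbers $a_k = \zeta^k \xi^{d-k}$ satisfy
\[
a_{k+1}\, a_j \leq a_k\, a_{j+1} \qquad (0 \leq j \leq k < d).
\]
For ample classes this is the log-concavity of $(a_k)$, and the nef case follows by taking limits.

\smallskip
(C) (Hodge index theorem.)
Let $d \geq 2$, and let $\xi$ be nef with $\xi^d > 0$.
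Then the symmetric form $(D,D') := D D' \xi^{d-2}/\xi^d$ on real divisor classes
is negative semi-definite on $\xi^{\perp}$.
Thus $(D,D) \leq (D,\xi)^2$, and if equality holds,
then $D - (D,\xi)\xi$ lies in the radical of the form.

\begin{lem}\label{lem:incidence}
  Let $P$ be a projective variety of dimension $N \geq 1$ with morphisms
  $w: P \rightarrow \PN$ and $u: P \rightarrow \Pv$ such that $w(z) \in u(z)$ for all $z \in P$.
  Let $\zeta$ and $\xi$ be the pull-backs of the hyperplane classes by $w$ and $u$.
  Set $a_k := \zeta^k \xi^{N-k}$ for $0 \leq k \leq N$, and $a_k := 0$ for $k > N$.
  If $j$ is the least index with $a_j \neq 0$, then
  \[
  a_{j+1} \geq a_j.
  \]
  If equality holds, then $a_j \geq a_{j+1} \geq a_{j+2} \geq \cdots$ and $a_{j+2} = a_{j+3}$.
\end{lem}
\begin{proof}
  The line bundle $\sO(-\zeta)$ is a subbundle of the kernel of
  $V \otimes \sO_P \rightarrow \sO(\xi)$.
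  The quotient has rank $N-1$ and total Chern class $(1-\zeta)^{-1}(1+\xi)^{-1}$.
  Its $N$-th Chern class vanishes, so that $\sum_k (-1)^k a_k = 0$; that is,
  \[
  (a_j - a_{j+1}) + (a_{j+2} - a_{j+3}) + \cdots = 0.
  \]
  Suppose $a_{j+1} \leq a_j$. By (B), we have $a_{k+1} \leq a_k$ for all $k \geq j$.
  Hence each bracket is non-negative, and therefore zero.
\end{proof}

\subsection{Two points in a moving hyperplane}

\begin{prop}\label{prop:two-points}
  Let $Z$ be a projective variety of dimension $N-1 \geq 1$ with morphisms
  $x, y: Z \rightarrow \PN$ and $u: Z \rightarrow \Pv$.
  Assume that $x \neq y$, that $u$ is generically finite onto its image,
  and that $x(z), y(z) \in u(z)$ for all $z$.
  Let $H_1, H_2, \xi$ be the pull-backs of the hyperplane classes by $x, y, u$, and set
  $h_i := H_i \xi^{N-2}/\xi^{N-1}$. Then the following holds.
  \begin{enumerate}
  \item $h_1 + h_2 \geq 1$.
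  \item Assume in addition that $h_1 < 1$, that $x(Z)$ is non-linear of dimension $\geq 2$,
    and that $u(z)$ is tangent to $x(Z)$ at $x(z)$ for general $z$.
    Then $h_1 + h_2 > 1$.
  \end{enumerate}
\end{prop}
\begin{proof}
  (a)
  Replacing $Z$ by a birational modification, we may assume that
  the lines $\lin{x(z), y(z)}$ form a subbundle $\sL \subset V \otimes \sO_Z$ of rank two.
  Set $\sigma := c_1(\sL^{\vee})$.
  Since $\sO(-H_1) \oplus \sO(-H_2) \rightarrow \sL$ is generically an isomorphism,
  $H_1 + H_2 - \sigma$ is effective or zero.
  We apply Lemma~\ref{lem:incidence} to $P = \PP(\sL)$ with its tautological map $w$ to $\PN$.
  Here
  \[
  a_0 = 0, \qquad a_1 = \xi^{N-1} > 0, \qquad a_2 = \sigma \xi^{N-2},
  \]
  where the products are taken on $Z$. Hence
  $(H_1+H_2)\xi^{N-2} \geq a_2 \geq a_1 = \xi^{N-1}$.

  (b)
  We have $N \geq 3$, and $h_1 > 0$ by (A).
  Suppose that $h_1 + h_2 = 1$.
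  Then $a_1 = a_2$, and the lemma gives $a_3 = a_4$.
  We use the form $(\ ,\ )$ of (C) on $Z$.
  It satisfies $(\sigma, \xi) = 1$ and $(H_1, H_1) \leq h_1^2$.
  Since $\sO(-H_1)$ is a subbundle of $\sL$, we have $c_2(\sL^{\vee}) = H_1(\sigma - H_1)$, and so
  \begin{equation}\label{eq:a3}
    a_3/a_1 = (\sigma, \sigma) - (H_1, \sigma - H_1).
  \end{equation}
  Here $(H_1, \sigma - H_1) \geq 0$, because $\sL^{\vee}$ is globally generated.

  \Step{1}
  Assume $a_3 > 0$.
  From $a_4 a_2 \leq a_3^2$ and $a_4 = a_3$, we get $a_3 \geq a_2 = a_1$.
  As $(\sigma,\sigma) \leq 1$, the equality \eqref{eq:a3} forces
  $(\sigma, \sigma) = 1$ and $(H_1, \sigma) = (H_1, H_1)$.
  By (C), $\sigma - \xi$ lies in the radical.
  Hence $h_1 = (H_1, \sigma) = (H_1,H_1) \leq h_1^2$, contrary to $0 < h_1 < 1$.

  \Step{2}
  Assume $a_3 = 0$, so that $a_k = 0$ for all $k \geq 3$.
  The map $(w,u)$ is generically finite onto its image, and thus $a_k > 0$ for $k = \dim w(P)$.
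  It follows that $w(P)$ is a surface, equal to $S := x(Z)$.
  Since $S$ is not a plane, it has no two-dimensional family of lines
  (otherwise it would be a cone with vertex at its general point).
  Hence the image of $Z$ in $\Gr(1, \PN)$ is a curve $B$.
  Therefore $(\sigma,\sigma) = 0$, and $(H_1, H_1) = (H_1, \sigma)$ by \eqref{eq:a3}.

  Let $L \in B$ be general, and let $Z_0$ be a component of the fiber of $Z \rightarrow B$ at $L$.
  Then $u$ maps $Z_0$ generically finitely onto $L^* \simeq \PP^{N-2}$.
  The map $x$ is non-constant on $Z_0$,
  since a general fiber of $x: Z \rightarrow S$ has dimension $N-3$.
  Take a local frame $v_1, v_2$ of the universal subbundle on $B$ near $L$,
  and let $v_1', v_2'$ be the derivatives at $L$ with respect to a local parameter of $B$.
  They do not both lie in $\lin{v_1, v_2}$.
  If $u \in L^*$ is tangent to $S$ at a smooth point $s_1v_1 + s_2v_2$ of $S$,
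  then $s_1 u(v_1') + s_2 u(v_2') = 0$.
  Thus, at a general point of $Z_0$,
  \[
  x = u(v_2')\, v_1 - u(v_1')\, v_2.
  \]
  So $x|_{Z_0}$ is the composite of $u$ with a non-constant linear projection $L^* \dashrightarrow L$.
  Restricting to the inverse image of a general line of $L^*$, we find
  $H_1 \xi^{N-3} \cdot [Z_0] = \xi^{N-2} \cdot [Z_0]$.
  The class $\sigma$ is represented by a sum of such components $Z_0$.
  Hence $(H_1, \sigma) = (\xi, \sigma) = 1$, and $1 = (H_1,H_1) \leq h_1^2$.
  This contradicts $h_1 < 1$.
\end{proof}

\section{Contact loci of varieties with the same dual}
\label{sec:main}

\begin{thm}[Main theorem]\label{thm:main}
  Let $X_1, X_2 \subsetneq \PN$ be projective varieties with $X_1^* = X_2^*$.
  Assume that one of the following holds:
  \begin{enumerate}
  \item $h(X_1) + h(X_2) < 1$.
  \item $h(X_1) + h(X_2) = 1$, $h(X_1) < 1$, and $r(X_1) \geq 2$.
  \end{enumerate}
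  Then $X_1 = X_2$, and a general $m$-th contact locus of this variety
  is linear for every $m$ with $\dim X_1 \leq m < N$.
\end{thm}

Taking $X_1 = X_2$, and then taking any two varieties satisfying \eqref{eq:half}, we obtain:

\begin{cor}\label{cor:linear}
  If $X$ satisfies \eqref{eq:half}, then a general $m$-th contact locus of $X$ is linear for every $m$.
  Two varieties satisfying \eqref{eq:half} coincide
  if they have the same dual variety, and in particular if they have the same Gauss image.
\end{cor}

We prove the theorem in \S\ref{sec:proof}, where we also give two classes of examples.
In \S\ref{sec:sharp} we show that \eqref{eq:half} is optimal.

\subsection{Linearity of general contact loci}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Set $Y := X_1^* = X_2^*$ and $\delta := N-1-\dim Y$.
  If $Y$ is a point, then $X_1$ and $X_2$ are the corresponding hyperplane.
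  We may thus assume $N' := N - \delta \geq 2$.
  For $u \in Y$, let $F_i(u) \subset \PN$ be the reduced fiber of $C(X_i) \rightarrow Y$.

  \Step{1}
  Let $M \subset \PN$ be a general $N'$-plane, and set
  \[
  \Gamma_i := \bigl(C(X_i) \cap (M \times \Pv)\bigr)_{red}.
  \]
  Then $\Gamma_i$ is irreducible of dimension $N'-1$.
  Indeed, if $X_i$ is linear, then $\Gamma_i$ is the product of a point and $Y$.
  Otherwise $\dim X_i > \delta$, and Bertini's theorem \cite[Th\'eor\`eme~6.10]{Jouanolou}
  applies to $C(X_i) \rightarrow \PN$.
  The class $H^{\delta} \cdot [C(X_i)]$ is a positive multiple of $[\Gamma_i]$, so that
  \begin{equation}\label{eq:h-Gamma}
    H \xi^{N'-2} \cdot [\Gamma_i] = h(X_i)\ \xi^{N'-1} \cdot [\Gamma_i].
  \end{equation}
  Since every $F_i(u)$ has dimension $\geq \delta$,
  the map $\Gamma_i \rightarrow Y$ is surjective, and hence generically finite.
  The $(\delta-1)$-plane $M^*$ does not meet $Y$.
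  Therefore $u \mapsto u \cap M$ is a finite morphism $Y \rightarrow M^{\vee}$,
  and it pulls back the hyperplane class to $\xi$.

  \Step{2}
  Let $Z$ be a component of $\Gamma_1 \times_Y \Gamma_2$ which dominates $Y$,
  and let $x, y: Z \rightarrow M$ be the maps given by the two factors.
  Suppose that $x \neq y$.
  We apply Proposition~\ref{prop:two-points} in $M \simeq \PP^{N'}$.
  As $Z \rightarrow \Gamma_i$ is surjective and generically finite,
  \eqref{eq:h-Gamma} gives $h_i = h(X_i)$.
  In case (a), this contradicts part (a) of the proposition.
  In case (b), the variety $x(Z) = X_1 \cap M$ has dimension $r(X_1) \geq 2$
  and degree $\deg X_1 > 1$, and $u \cap M$ is tangent to it at $x$ for a general point of $Z$.
  This contradicts part (b).

  Hence $x = y$ on every such $Z$.
  This means that, for general $u \in Y$,
  the set $(F_1(u) \cup F_2(u)) \cap M$ is a single point.
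  The pairs $(u, M)$ with this property form a constructible set,
  which therefore contains a dense open subset of $Y \times \Gr(N', \PN)$.
  So, for general $u$, the reduced scheme $F_1(u) \cup F_2(u)$,
  which has pure dimension $\delta$, is of degree one.
  Thus $F_1(u) = F_2(u)$ is a $\delta$-plane.
  It follows that $C(X_1) = C(X_2)$, and $X := X_1 = X_2$.

  \Step{3}
  We pass to arbitrary $m$ as in \cite[pp.~108--109]{KP}.
  Let $Y^{\circ} \subset Y$ be a dense open set over which $F_1(u)$ is linear.
  For a general tangent $m$-plane $W$, the set $W^* \cap Y^{\circ}$ is dense in $W^*$.
  Hence
  \[
  \{\, x \in X^{sm} \mid \TT_xX \subset W \,\}
  = X^{sm} \cap \bigcap_{u \in W^* \cap Y^{\circ}} F_1(u).
  \]
  This is a non-empty open subset of a linear variety.
\end{proof}

\begin{cor}\label{cor:normal}
  Let $X \subset \PN$ be a smooth projective variety of dimension $n \geq 2$
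  with $H^0(X, N_{X/\PN}(-3)) \neq 0$.
  Then $r(X) = n$ and $X$ satisfies \eqref{eq:half}.
  Hence, for every $m$, a general tangent $m$-plane is tangent to $X$ at exactly one point.

  The hypothesis holds if $X$ is the scheme-theoretic intersection of an
  $(n+1)$-dimensional projective variety with a hypersurface of degree $\geq 3$.
\end{cor}
\begin{proof}
  On $C(X)$, the line bundle $\sO(\xi)$ is the universal quotient of $N_{X/\PN}(-1)$.
  A non-zero section of $N_{X/\PN}(-3)$ thus gives a non-zero section of $\sO(\xi - 2H)$.
  By (A), we have $\mu_k \geq 2\mu_{k-1}$ for $1 \leq k \leq n$.
  So $r(X) = n$ and $h(X) \leq 1/2$.
  General contact loci are linear and finite, hence are points.

  If $X$ is cut out on $X'$ by a hypersurface of degree $d \geq 3$,
  then $X'$ is smooth along $X$, and $\sO_X(d) = N_{X/X'} \subset N_{X/\PN}$.
\end{proof}

\begin{ex}
  Let $X$ be a hypersurface of degree $d \geq 3$ and dimension $n \geq 2$ with isolated singularities,
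  and let $e$ be the sum of the multiplicities of its Jacobian ideal at the singular points.
  Then $C(X)$ is the blow-up of this ideal, and $\xi = (d-1)H - E$ for the exceptional divisor $E$.
  Hence $\mu_{n-1} = d(d-1)^{n-1}$ and $\mu_n = d(d-1)^n - e$.
  So the Gauss map is generically injective whenever $e \leq d(d-3)(d-1)^{n-1}$.
\end{ex}

\subsection{Optimality of the bound}
\label{sec:sharp}

Here we assume $p > 0$.
Elliptic curves with non-injective Gauss maps were found by Kaji \cite{Kaji};
we recall one construction.

\begin{ex}\label{ex:elliptic}
  Let $s \geq 2$ be prime to $p$.
  Take an ordinary elliptic curve $E$ and a line bundle $B$ on $E$ of order $ps$.
  Embed the ruled surface $\PP(\sO_E \oplus B)$ in a projective space so that its fibers are lines.
  A trivialization of $B^{\otimes ps}$ defines a cyclic cover $D \rightarrow E$
  in the total space of $B$, with local equations $z^{ps} = f$ for units $f$ on $E$.
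  The forms $df/f$ glue to a regular form on $E$.
  It is non-zero, since otherwise the $p$-th roots of the $f$ would trivialize $B^{\otimes s}$.
  So it vanishes nowhere.
  Hence $D$ is smooth, and is tangent to the fiber of the ruled surface at each of its points.
  The direct image of $\sO_D$ is $\bigoplus_{0 \leq i < ps} B^{-i}$,
  so $D$ is connected of genus one.
  Thus $r(D) = 1$ and $h(D) = 1/2$, while each fiber of the Gauss map consists of $s$ points.
\end{ex}

\begin{ex}\label{ex:join}
  Let $r \geq 2$. Let $D \subset \PP(V_1)$ be as above,
  and let $F \subset \PP(V_2)$ be a smooth hypersurface of dimension $r-1$ and degree $d \geq 2$.
  Consider the join $J \subset \PP(V_1 \oplus V_2)$ of $D$ and $F$.
  The tangent space of the affine cone over $J$ at a general point $(v_1,v_2)$
  is the direct sum of those of the cones over $D$ and $F$.
  Hence a general fiber of the Gauss map of $J$ is a finite union of at least $s$ lines.

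  Let $H_1, \xi_1$ and $H_2, \xi_2$ be the hyperplane classes on $C(D)$ and $C(F)$.
  The fiber product of $\PP(\sO(-H_1) \oplus \sO(-H_2))$ and $\PP(\sO(-\xi_1) \oplus \sO(-\xi_2))$
  over $C(D) \times C(F)$ maps birationally onto $C(J)$.
  Pushing forward the powers of $H$ and $\xi$ to $C(D) \times C(F)$, we get
  $\mu_k(J) = \sum_{i+j=k} \mu_i(D)\mu_j(F)$.
  Therefore
  \[
  r(J) = r, \qquad h(J) = h(D) + h(F) = \frac12 + \frac{1}{d-1},
  \]
  and $h(J)$ tends to $1/2$ as $d \rightarrow \infty$.
\end{ex}

\section{Smooth complete intersections}
\label{sec:ci}

\begin{thm}\label{thm:ci}
  Let $X \subset \PN$ be a smooth non-linear complete intersection of dimension $n \geq 1$.
  Then a general $m$-th contact locus of $X$ is a single point for every $m$ with $n \leq m < N$.
\end{thm}

By Step~3 of the proof of Theorem~\ref{thm:main}, it is enough to treat $m = N-1$.
We may also replace $\PN$ by the linear span of $X$.
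The main theorem covers all cases except plane cubics and intersections of quadrics,
and we begin with the latter.

\subsection{Intersections of quadrics}
\label{sec:quadrics}

Let $X \subset \PP(V)$ be a smooth complete intersection of $c$ quadrics, with $n = N-c \geq 1$.
Let $\Lambda$ be the $c$-dimensional space spanned by its equations.
For $q \in \Lambda$ and $v, v' \in V$, we set
\[
q(v,v') := q(v+v') - q(v) - q(v'), \qquad q \cdot v := q(v, -) \in V^{\vee}.
\]
The smoothness of $X$ means that
\begin{equation}\label{eq:smooth}
  q \cdot x \neq 0 \quad \text{for all } q \in \Lambda \setminus \{0\} \text{ and } x \in X.
\end{equation}
We have $C(X) = X \times \PP(\Lambda)$, and the conormal map is $(x,q) \mapsto q \cdot x$.
Thus $\xi = H + \ell$, where $\ell$ is the hyperplane class of $\PP(\Lambda)$.
In particular the conormal map is finite, and $X^*$ is a hypersurface.

\begin{lem}[cf.~\cite{KP}]\label{lem:no-center}
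  If $c \geq 2$, then no non-zero $v \in V$ satisfies $q \cdot v = 0$ for all $q \in \Lambda$.
\end{lem}
\begin{proof}
  Such a point $v$ lies on every tangent hyperplane of $X$.
  Then the hypersurface $X^*$ is the dual variety of $\{v\}$.
  We have $h(\{v\}) = 0$, and $h(X) < 1$ by \eqref{eq:h-equal}.
  Theorem~\ref{thm:main} gives $X = \{v\}$, which is absurd.
\end{proof}

Now assume that $c \geq 2$ and that the conormal map is not generically injective.
Then $C(X) \times_{X^*} C(X)$ has a component $Z$, other than the diagonal, which dominates $X^*$.
It has dimension $n+c-1$, and both projections $Z \rightarrow C(X)$ are finite and surjective.
We write its points as
\[
(x, q, y, q') \quad \text{with} \quad q \cdot x = q' \cdot y \ \text{ in } \Pv.
\]
By \eqref{eq:smooth}, we have $x \neq y$ at a general point of $Z$.
Let $H_1, \ell_1, H_2, \ell_2$ be the hyperplane classes given by $x, q, y, q'$. Then
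\begin{equation}\label{eq:classes}
  H_1 + \ell_1 = H_2 + \ell_2.
\end{equation}
The next two lemmas contradict each other, and thus show that $Z$ cannot exist.

\begin{lem}\label{lem:line-in}
  For a general point of $Z$, the line $\lin{x,y}$ is contained in $X$.
\end{lem}
\begin{proof}
  Define $\alpha = \alpha(x,y) \in \Lambda^{\vee}$ by $\alpha(g) := g(x,y)$.
  For $g \in \Lambda$ we have $g(sx+ty) = st\,\alpha(g)$.
  Hence the line lies in $X$ if and only if $\alpha = 0$.
  Suppose that $\alpha \neq 0$ at a general point of $Z$.

  \Step{1}
  Fix a general point $x \in X$, and a component $Z_x$ of the fiber of the first projection
  $Z \rightarrow X$ at $x$.
  Then $q: Z_x \rightarrow \PP(\Lambda)$ is finite and surjective,
  and $\alpha$ is not identically zero on $Z_x$.
  We show that $q'$ is constant on $Z_x$.

  The hyperplane $q \cdot x$ contains $y$, so that $\alpha(q) = 0$.
  We apply Lemma~\ref{lem:incidence} in the projective space $\PP(\Lambda^{\vee}) \simeq \PP^{c-1}$,
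  taking for $P$ the graph of $\alpha: Z_x \dashrightarrow \PP(\Lambda^{\vee})$,
  with $w = \alpha$ and $u = q$.
  Since $\alpha$ is linear in $y$, the class $H_2 - \zeta$ is effective or zero on $P$.
  Moreover $H_2 = \ell_1 - \ell_2$ on $P$ by \eqref{eq:classes}.
  As $a_0 = \ell_1^{c-1} > 0$, the lemma gives
  \[
  \ell_1^{c-1} \leq \zeta\, \ell_1^{c-2} \leq H_2\, \ell_1^{c-2} = \ell_1^{c-1} - \ell_2\, \ell_1^{c-2}.
  \]
  By (A), $q'$ is constant on $Z_x$. We denote a vector representing its value by $q_0$.

  By symmetry, $q$ is constant on each component of a general fiber of $y: Z \rightarrow X$.
  Hence the image $Z^{\flat}$ of $(y,q): Z \rightarrow X \times \PP(\Lambda)$ has dimension $n$.
  Comparing dimensions, we see that the finite morphism
  \begin{equation}\label{eq:surj}
    (y,q,q'): Z \rightarrow Z^{\flat} \times \PP(\Lambda)
  \end{equation}
  is surjective.

  \Step{2}
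  Set $F := y(Z_x) \subset X$. Since $(y,q')$ is finite, $F$ has dimension $c-1$.
  We show that $F$ is linear.
  Let $U \subset V$ be the linear span of the cone over $F$.
  We have $q_0 \cdot U \subset \Lambda \cdot x$.
  By \eqref{eq:smooth}, there is a unique linear map $\phi: U \rightarrow \Lambda$ such that
  \begin{equation}\label{eq:phi}
    q_0 \cdot v = \phi(v) \cdot x \qquad (v \in U),
  \end{equation}
  and $\phi$ has no zero on $F$.
  The image of $Z_x$ in $Z^{\flat}$ is $T = \{\, (y, \phi(y)) \mid y \in F \,\}$.
  Thus $\ell_1 = H_2$ on $T$.

  Let $g \in \Lambda$ be any non-zero element.
  By the surjectivity of \eqref{eq:surj}, some closed subvariety $Z' \subset Z$ maps onto $T \times \{g\}$.
  On $Z'$ we have $H_1 = H_2 + \ell_2 - \ell_1 = 0$,
  so the first coordinate is a constant $x' \in X$ on $Z'$.
  It follows that the two linear maps
  \[
  U \rightarrow V^{\vee}, \qquad v \mapsto g \cdot v \quad \text{and} \quad v \mapsto \phi(v) \cdot x',
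  \]
  are non-zero and proportional at each point of $F$.
  Their ratio is a regular function on the projective variety $F$, hence is constant.
  As $F$ spans $U$, we get $g \cdot v = 0$ for all $v \in \ker \phi$.
  Since $g$ is arbitrary, Lemma~\ref{lem:no-center} shows that $\phi$ is injective.
  Therefore $\dim U = c$, the map $\phi$ is bijective, and $F = \PP(U)$.

  \Step{3}
  Set $y_0 := \phi^{-1}(q_0) \in U$ and $v_0 := y_0 - x$.
  Then $q_0 \cdot v_0 = 0$ by \eqref{eq:phi}.
  Any $g \in \Lambda$ can be written as $\phi(v)$ with $v \in U$, and then
  $g(x, v_0) = q_0(v, v_0) = 0$. Hence
  \[
  g(v_0) = g(y_0) - g(x) - g(x, v_0) = 0.
  \]
  If $v_0 \neq 0$, then $v_0$ is a point of $X$ violating \eqref{eq:smooth}.
  So $x = y_0$ lies in the linear variety $F \subset X$.
  Then $\alpha = 0$ on $Z_x$, a contradiction.
\end{proof}

\begin{lem}\label{lem:line-out}
  For a general point of $Z$, the line $\lin{x,y}$ is not contained in $X$.
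\end{lem}
\begin{proof}
  Suppose that it is contained in $X$.
  Take a general point $z = (x,q,y,q')$ of $Z$, with vectors normalized by $q \cdot x = q' \cdot y$.
  Then $q$ and $q'$ are linearly independent,
  since $q' = aq$ would give $q \cdot (x - ay) = 0$, contrary to \eqref{eq:smooth}.
  The points
  \[
  (x+ty,\ q,\ y,\ q'+tq) \qquad (t \in K)
  \]
  form a curve in $C(X) \times_{X^*} C(X)$ through $z$.
  This curve lies in $Z$, because $z$ lies on no other component.
  Let $Z_q$ be a component, containing this curve, of the fiber of $q: Z \rightarrow \PP(\Lambda)$.
  Then $x: Z_q \rightarrow X$ is finite and surjective, and $q'$ is non-constant on $Z_q$.
  On $Z_q$ we have $\ell_1 = 0$. By \eqref{eq:classes} and (A),
  \begin{equation}\label{eq:positive}
    H_1 - H_2 = \ell_2, \qquad \ell_2\, H_1^{n-1} > 0.
  \end{equation}

  \Step{1}
  After a birational modification of $Z_q$, we have subbundles
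  \[
  \sL \subset V \otimes \sO, \qquad \sL' \subset \Lambda \otimes \sO, \qquad \sK \subset \sL' \otimes \sL
  \]
  of ranks $2, 2, 1$, whose fibers at a general point are spanned by
  $x$ and $y$, by $q$ and $q'$, and by $q \otimes x - q' \otimes y$, respectively.
  By continuity, every fiber of $\sL$ is a line in $X$,
  and $\sK$ lies in the kernel of $\Lambda \otimes V \rightarrow V^{\vee}$.
  By \eqref{eq:smooth}, every fiber of $\sK$ is then spanned by a tensor of rank two.
  Hence the maps
  \[
  \sK \rightarrow (\sL'/\sO q) \otimes \sL, \qquad \sK \rightarrow \sL' \otimes (\sL/\sO(-H_2))
  \]
  vanish nowhere.
  Their images lie in the line subbundles $(\sL'/\sO q) \otimes \sO(-H_2)$
  and $\sO q \otimes (\sL/\sO(-H_2))$, because this is so at a general point.
  Therefore
  \[
  \sL/\sO(-H_2) \simeq \sK \simeq (\sL'/\sO q) \otimes \sO(-H_2).
  \]
  Write this line bundle as $\sO(-B)$.
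  Since $\sL'/\sO q$ is a subbundle of a trivial bundle, $B$ is nef.
  Since $x$ induces a non-zero map $\sO(-H_1) \rightarrow \sO(-B)$,
  the class $H_1 - B$ is effective or zero.

  \Step{2}
  Let $\sT$ be the kernel of the surjection
  $V \otimes \sO \rightarrow \Lambda^{\vee} \otimes \sO(H_1)$,
  whose fiber is the affine cone over $\TT_xX$.
  It contains $\sL$, and $\sT/\sL$ has rank $n-1$. So $c_n(\sT/\sL) = 0$.
  Up to sign, this class is the part of degree $n$ of
  \begin{multline*}
    \frac{1}{(1-H_1)^c (1+H_2)(1+B)} \\
    = \Bigl(1 + \frac{H_1 - H_2}{1-H_1}\Bigr) \Bigl(1 + \frac{H_1 - B}{1-H_1}\Bigr)
    \frac{1}{(1-H_1)^{c-2}(1-H_2^2)(1-B^2)}.
  \end{multline*}
  We expand the right hand side, using $H_1 - H_2 = \ell_2$ and $c \geq 2$.
  Every term of degree $n$ is a product of nef classes and at most one factor $H_1 - B$,
  with a non-negative coefficient.
  One of the terms is $\ell_2 H_1^{n-1}$.
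  By (A) and \eqref{eq:positive}, the sum is positive, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ci}]
  As noted above, we may assume that $m = N-1$
  and that all $c$ equations of $X$ have degree $\geq 2$.
  By Example~\ref{ex:ci}, we have $r(X) = n$, so a general contact locus is finite.

  Suppose that some equation has degree $\geq 3$.
  By the same example, $X$ satisfies \eqref{eq:half} unless it is a plane cubic,
  and Corollary~\ref{cor:linear} applies.
  A smooth plane cubic has no bitangent line, by B\'ezout's theorem.

  Suppose that all the equations are quadrics.
  For $c \geq 2$, the assertion follows from Lemmas~\ref{lem:line-in} and~\ref{lem:line-out}.
  For $c = 1$, let $q \cdot x = q \cdot y$ for vectors $x, y$ on the quadric $q = 0$.
  Then $q \cdot (x-y) = 0$ and $q(x-y) = -q(x,y) = -q(y,y) = 0$.
  So $x = y$ by \eqref{eq:smooth}.
\end{proof}

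\subsection{Complete intersections with the same Gauss image}
\label{sec:same-image}

Let $X$ be a smooth quadric hypersurface defined by $q$.
If the bilinear form of $q$ is non-degenerate, then $X^*$ is again such a quadric, and $X^{**} = X$.
Otherwise $p = 2$, $\dim X$ is odd, and the radical of the form is a point $v$, the center of $X$.
In this case $X^*$ is the hyperplane $\{v\}^*$.

\begin{thm}\label{thm:unique}
  Let $X_1, X_2 \subset \PN$ be distinct smooth non-linear complete intersections of dimension $n \geq 2$.
  They have the same Gauss image if and only if $p = 2$, $n$ is odd,
  and they are quadrics in the same $(n+1)$-plane with the same center.
\end{thm}
\begin{proof}
  The ``if'' part was just observed. Assume that the Gauss images coincide.
  Then $X_1$ and $X_2$ have the same linear span, which we may take to be $\PN$,
  and $X_1^* = X_2^*$. Set $c := N-n$.
  By Example~\ref{ex:ci} and Corollary~\ref{cor:linear},
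  they cannot both have an equation of degree $\geq 3$.
  So we may assume that $X_1$ is an intersection of $c$ quadrics.
  Let $X_2$ have multidegree $(e_1+1, \dots, e_c+1)$.

  \Step{1}
  We show that $X_2$ is also an intersection of quadrics.
  Let $Z \subset X_1 \times X_2$ be a component of the fiber product of the Gauss maps
  which dominates the common image.
  Write $x, y$ for its projections, and $H_1, H_2$ for the hyperplane classes.
  By Theorem~\ref{thm:ci}, both projections are surjective and generically injective.
  Their degrees $b_1, b_2$ are thus powers of $p$ (and are $1$ if $p = 0$).
  The bundles $N_{X_i/\PN}^{\vee}(1)$ pull back to the same subbundle of $V^{\vee} \otimes \sO_Z$, so that
  \[
  \sO(-H_1)^{\oplus c} \simeq \bigoplus_i \sO(-e_iH_2).
  \]
  There are non-zero maps in both directions between $\sO(-H_1)$ and each $\sO(-e_iH_2)$.
  Hence all the $e_i$ are equal to one integer $e$, and $\sO(H_1) \simeq \sO(eH_2)$.
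  Computing $H_1^n$, we get
  \[
  2^c\, b_1 = e^n (e+1)^c\, b_2.
  \]
  Suppose $e \geq 2$. Then $e(e+1)$ has an odd prime factor, and every such factor equals $p$.
  In particular $b_1$ and $b_2$ are odd.
  If $e$ is odd, then comparing powers of $2$ gives $e+1 \equiv 2 \pmod 4$.
  Then $e$ and $e+1$ both have odd prime factors, which is impossible.
  If $e$ is even, then comparing powers of $2$ gives $c \geq n$.
  By \eqref{eq:h-equal}, we then have $h(X_1) \leq n/(2n-1) \leq 2/3$ and $h(X_2) \leq 1/3$,
  and Theorem~\ref{thm:main} gives $X_1 = X_2$.
  Therefore $e = 1$.

  If $c = 1$, the assertion now follows from the description of duals of quadrics above.
  It remains to exclude $c \geq 2$.

  \Step{2}
  Let $c \geq 2$, and let $\Lambda_i$ be the space of quadrics defining $X_i$.
  We identify $\sO(H_2)$ with $\sO(H_1)$,
  and regard $x$ and $y$ as maps $\sO(-H_1) \rightarrow V \otimes \sO_Z$.
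  The two descriptions $\Lambda_i \otimes \sO(-H_1)$ of the conormal bundle
  differ by a constant isomorphism $\Lambda_1 \rightarrow \Lambda_2$, $q \mapsto q'$.
  That is, $q \cdot x = q' \cdot y$ on $Z$ for all $q \in \Lambda_1$.
  By Lemma~\ref{lem:no-center}, the linear maps
  \[
  j_1, j_2: V \rightarrow \Hom(\Lambda_1, V^{\vee}), \qquad
  j_1(v)(q) := q \cdot v, \quad j_2(v)(q) := q' \cdot v,
  \]
  are injective. They have the same image, since $j_1(x) = j_2(y)$ and each $X_i$ spans $\PN$.
  Set $g := j_2^{-1} j_1 \in \mathrm{GL}(V)$. Then $y = gx$ on $Z$, and $X_2 = gX_1$.
  Hence $g$ is not a scalar, and
  $g\,\TT_xX_1 = \TT_{gx}X_2 = \TT_xX_1$ for all $x \in X_1$.

  There is a non-zero $\eta \in K[g]$ of rank at most $(N+1)/2$.
  Indeed, if $g$ has several eigenvalues, take the projector onto a smallest generalized eigenspace;
  if it has a single eigenvalue $a$, take the last non-zero power of $g - a$.
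  The transpose of $\eta$ preserves $N_{X_1/\PN}^{\vee}(1) = \Lambda_1 \otimes \sO_{X_1}(-1)$,
  and so acts on it by a constant endomorphism $\theta$ of $\Lambda_1$.
  Since $X_1$ spans $\PN$, this means that
  \[
  q(v', \eta v) = (\theta q)(v', v) \qquad (q \in \Lambda_1,\ v, v' \in V).
  \]
  By Lemma~\ref{lem:no-center}, there is $q$ with $\theta q \neq 0$.
  We have $(\theta q) \cdot v = 0$ for all $v \in \ker \eta$.
  By \eqref{eq:smooth}, $\PP(\ker \eta)$ does not meet $X_1$.
  Hence $c \geq \dim \ker \eta \geq (N+1)/2$, that is, $c \geq n+1$.
  Now \eqref{eq:h-equal} gives $h(X_1) = h(X_2) \leq 1/2$,
  and Theorem~\ref{thm:main} gives $X_1 = X_2$, a contradiction.
\end{proof}

\begin{rem}
  For hypersurfaces, the Gauss image is the dual variety,
  so Theorem~\ref{thm:unique} is the analogue of Homma's theorem in dimension $n \geq 2$.
  In higher codimension, Corollary~\ref{cor:linear} shows that the dual variety
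  distinguishes smooth complete intersections of dimension $\geq 2$
  having an equation of degree $\geq 3$.
  We have not decided whether the dual variety can replace the Gauss image
  in Theorem~\ref{thm:unique} when one of the two varieties is an intersection of quadrics.
\end{rem}

\end{document}
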